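# The homological fundamental lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be an endoscopic group of a reductive group $G$, attached to a point $\kappa$ of the dual torus. Let $\gamma$ and $\gamma_H$ be matching regular semisimple elements of the loop Lie algebras. We prove that, after localization at $\kappa$, the homology of the affine Springer fiber of $\gamma$ is induced from that of $\gamma_H$. The isomorphism holds in each degree and respects the extended affine Weyl group, the centralizer and Frobenius.

Goresky, Kottwitz and MacPherson obtained such an isomorphism for unramified elements, assuming their purity conjecture. We make neither assumption, and we allow coefficients of positive characteristic. The argument uses neither weights nor the decomposition theorem, so it also gives a new proof of the fundamental lemma for Lie algebras.

## Introduction

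**0.1. The goal of this work.**

Bezrukavnikov and Varshavsky [BV] express the endoscopic characters $\chi^\kappa_\lambda$ of depth zero $L$-packets as alternating traces on derived coinvariants of the homology of affine Springer fibers. They deduce that $\chi_\lambda^\kappa$ has the invariance property required of a transfer from the endoscopic group $H$. The affine Springer fibers of $H$ do not enter their argument. In a geometric theory of endoscopy, the homology groups themselves should come from $H$.

The same question underlies the approach of [GKM] to the fundamental lemma. Ngô's proof [N] bypasses it: he compares the cohomology of global spaces and extracts a local equality of numbers. Here we prove the local isomorphism.

**0.2. Main results.**

(a) Let $k=\overline{\mathbb F}_q$ and $\mathcal O=k[[t]]$. Let $G$ be a pinned connected reductive group over $k$, with maximal torus $T$, roots $R$ and Weyl group $W$. Put $\Lambda=X_*(T)$ and $\widetilde W=\Lambda\rtimes W$. As in [BV] and [N], we assume that $p=\operatorname{char}k$ exceeds twice the Coxeter number. The coefficient field $\mathbb E$ is an algebraic extension of $\mathbb Q_\ell$ or of $\mathbb F_\ell$, where $\ell\ne p$.

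Fix any character $\kappa:\Lambda\to\mathbb E^\times$. Let $H$ be the pinned group with maximal torus $T$ and roots $R_H=\{\alpha\in R\mid\kappa(\alpha^\vee)=1\}$. We have a map $\mathfrak c_H=\mathfrak t/W_H\to\mathfrak c_G=\mathfrak t/W$, and a function $\operatorname{Res}=\prod_{\alpha\in R^+\smallsetminus R_H}\alpha$ on $\mathfrak c_H$.

(b) Let $b\in\mathfrak c_H(\mathcal O)$ have generically regular semisimple image in $\mathfrak c_G$, and put $r=\operatorname{val}\operatorname{Res}(b)$. Let $\gamma_H\in\mathfrak h(\mathcal O)$ and $\gamma\in\mathfrak g(\mathcal O)$ be the corresponding points of the Kostant sections. Their centralizers are the same torus $S$ over $k((t))$.

The group $\widetilde W\times\pi_0(LS)$ acts on the homology of the affine Springer fiber $\mathrm{Fl}_{G,\gamma}$, where $\widetilde W$ acts by Lusztig's construction [Lu], normalized as in [BV]. We view $\kappa$ as a character of $\pi_0(LS)$ through $\pi_0(LS)\to\pi_0(LH)=\Lambda/\mathbb ZR_H^\vee$. A subscript $\kappa$ denotes localization at the corresponding maximal ideal of $\mathbb E[\pi_0(LS)]$.

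**Theorem A.** *(a) There are $\widetilde W_H\times\pi_0(LS)$-equivariant maps*
$$c:H_{i-2r}(\mathrm{Fl}_{H,\gamma_H})(r)\longrightarrow H_i(\mathrm{Fl}_{G,\gamma})$$
*which induce, for all $i$, isomorphisms*
$$\operatorname{Ind}_{\widetilde W_H}^{\widetilde W}H_{i-2r}(\mathrm{Fl}_{H,\gamma_H})_\kappa(r)\xrightarrow{\ \sim\ }H_i(\mathrm{Fl}_{G,\gamma})_\kappa .$$

*(b) Suppose that the pinned groups $G,H$ have $\mathbb F_q$-structures whose Frobenius elements satisfy $\sigma_H=w_H\sigma_G$ on $\Lambda$, with $w_H\in W$. Suppose that $\sigma_H$ fixes $\kappa$ and $b$. Then $c$ can be chosen so that $c\circ\sigma_H=w_H\sigma_G\circ c$.*

The map $c$ is constructed from auxiliary choices, and we do not claim that it is independent of them.

(c) By [BV, Appendix B], the spaces on the left in the next corollary are the terms of the formula of [BV] for $\chi^\kappa_\lambda$ at topologically unipotent elements. Since $\kappa$ is central for $H$, the spaces on the right are the terms of the stable character of $H$.

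**Corollary B.** *Let $\mathbb E=\overline{\mathbb Q}_\ell$, and let $Z(G)$ be connected. Let $\gamma\in\mathfrak g(\mathcal O)$ be a generically regular semisimple point of the Kostant section. Then for all $i,j$,*
$$H_j\big(\Lambda,H_i(\mathrm{Fl}_{G,\gamma})\otimes\kappa\big)\simeq\bigoplus_{b}H_j\big(\Lambda,H_{i-2r(b)}(\mathrm{Fl}_{H,\gamma_H(b)})\otimes\kappa\big)(r(b)),$$
*where $b$ runs over the points of $\mathfrak c_H(\mathcal O)$ above the image of $\gamma$. The isomorphism commutes with $W_H$. If $G,H,\kappa,\gamma$ are rational, it can be chosen to commute with $\sigma_H=w_H\sigma_G$.*

(d) Taking traces, we recover Ngô's theorem. We use the measures of [N, Théorème 1.11.1].

**Corollary C.** *In the situation of Theorem A(b), with $\mathbb E=\overline{\mathbb Q}_\ell$, we have*
$$O^\kappa_\gamma(1_{\mathfrak g(\mathbb F_q[[t]])})=q^r\,SO_{\gamma_H}(1_{\mathfrak h(\mathbb F_q[[t]])}).$$

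**0.3. Outline of proofs.**

(a) We first prove a global isomorphism for rigidified Hitchin spaces of $\mathbb P^1$ (Theorem 3.2.3). We do not restrict to the anisotropic locus, so the Hitchin maps are neither proper nor of finite type. A correspondence gives a morphism between the direct images for $G$ and $H$, and we must show that its localized cone vanishes.

(b) Each tangent space of the Hitchin base contains a subspace $V_a$ whose vectors lift at every point of the Hitchin fiber. This subspace is the same for $G$, for $H$ and for their Levi subgroups. Vanishing cycles show that the support of the cone is tangent to $V_a$. Differentiating eigenvalues then shows that its generic points have only rank one singularities. At such points the cone vanishes by a computation with chains of projective lines.

(c) The local theorem follows from the product formula, Nakayama's lemma and duality.

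**0.4. Comparison with earlier work.**

(a) For $\gamma$ split over $k((t))$ and $\mathbb E=\overline{\mathbb Q}_\ell$, an isomorphism of this kind is proved in [GKM] under the purity conjecture. There it suffices to invert the elements $1-\alpha^\vee$ with $\alpha\notin R_H$. Laumon [La] introduced deformations of global curves into this problem.

(b) Over the anisotropic locus and for $\mathbb E=\overline{\mathbb Q}_\ell$, our global theorem is a form of Ngô's geometric stabilization. Its parabolic version, and the idea of realizing it by the closure of a graph, are due to Yun [Y1]. Those proofs rest on the decomposition theorem. When $S$ is isotropic, anisotropic Hitchin fibers involve only derived coinvariants of the local homology. The works [CL1], [CL2] and [HD] go beyond the anisotropic locus by truncation and prove identities of weighted orbital integrals.

(c) The rigidified spaces are taken from [Y2]. For $GL_n$, Lemma 1.2.2 goes back to Fantechi, Göttsche and van Straten [FGS], and Lemma 1.2.3 is the classical density of nodal curves in equigeneric families [DH]. Bounding supports by the differential of a map is an idea of Migliorini and Shende [MS]. Reduction to nodal curves is used in [MSV].

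**0.5. Notation and conventions.**

(a) For a scheme $Y$ of finite type, $D(Y)$ is the ind-completion of the $\infty$-category of constructible $\mathbb E$-complexes. We extend it to stacks by descent, as in [BKV]. For a map $f$ locally of finite type, $f_!\mathbb E$ is the colimit of the direct images from quasi-compact open subsets. Nearby and vanishing cycles $\Psi_g,\Phi_g$ are extended by continuity. We put $H_i(Y)=H_c^{-i}(Y,\omega_Y)$, and we ignore nilpotents and universal homeomorphisms.

(b) Let $Y_1\xleftarrow{p_1}C\xrightarrow{p_2}Y_2$ be proper maps. A *correspondence of degree $n$* is a class in $H^{-2n}(C,p_2^!\mathbb E(-n))$. It induces a map
$$R\Gamma_c(Y_1)\to R\Gamma_c(Y_2)[-2n](-n),$$
a relative version over any common base, and a transposed map $H_{i-2n}(Y_2)(n)\to H_i(Y_1)$. These are compatible with composition and base change. If $Y_2$ is smooth and $C$ has pure dimension $\dim Y_2+n$, then $[C]$ is such a class.

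(c) The letter $\Omega$ denotes an algebraically closed extension of $k$. The geometric facts quoted from [N] hold over $\Omega$ with the same proofs. An element of $\mathfrak t$ is called *regular* if no root of $G$ vanishes on it, and $\mathfrak t^{\rm rs}$ is the set of such elements.

**0.6. Plan of the paper.** Section 1 introduces the Hitchin spaces and the subspaces $V_a$. Section 2 treats vanishing cycles. Section 3 proves the global isomorphism. Section 4 deduces the results stated above.

## 1. Hitchin spaces of the projective line

In Sections 1 and 2, $M$ denotes $G$, $H$, or a Levi subgroup of one of them containing $T$.

### 1.1. Definitions

**1.1.1. The base.** Let $X=\mathbb P^1$, and fix an even integer $d\ge2$. Trivialize $\mathcal O_X(d)$ on $\mathbb A^1$ and near $\infty$ in the usual way.

Let $\mathcal A_M$ be the variety of pairs $(a,\tau)$, where $a$ is a section of the twist of $\mathfrak c_M$ by $\mathcal O_X(d)$, and $\tau\in\mathfrak t^{\rm rs}$ lies above $a(\infty)$. We usually omit $\tau$ from the notation. Let $\mathcal A'_M$ classify pairs $(a,v)$, where $a\in\mathcal A_M$ and $v\in\mathfrak t$ lies above $a(0)$.

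If $R_{M'}\subseteq R_M$, then $\mathcal A_{M'}\to\mathcal A_M$ is a closed embedding [N, §6.3]. Each $w\in W_M$ therefore gives a closed embedding
$$\nu_w:\mathcal A'_{M'}\to\mathcal A'_M,\qquad(a,v)\mapsto(a,wv).$$

**1.1.2. The total space.** Let $\overline{\mathcal M}_M\to\mathcal A_M$ be the stack of Higgs bundles $(E,\phi)$ with $\phi\in H^0(X,\operatorname{ad}E(d))$, together with a point $\tau$ as above. Let $\mathcal M_M$ classify in addition

- a Borel reduction of $E_0$ compatible with $\phi(0)$;
- an isomorphism of $(E,\phi)_\infty$ with the Kostant representative of $a(\infty)$.

The second datum is a $T$-torsor, called the *rigidification*. By [Y2, §3], $\mathcal M_M$ is an algebraic space locally of finite type. The Borel reduction determines $v$, so we get a map $f_M:\mathcal M_M\to\mathcal A'_M$.

**1.1.3. Symmetries.**

(a) Let $J_M$ be the regular centralizer over $\mathfrak c_M$. The $J_{M,a}$-torsors on $X$ trivialized at $\infty$ form a smooth commutative group space $\mathcal P_M\to\mathcal A_M$, which acts on $\mathcal M_M$. The point $\tau$ identifies $J_{M,a}$ with $T$ on the formal disc at $\infty$. Gluing by $\lambda(t^{-1})$ thus defines a homomorphism $\Lambda\to\mathcal P_M$.

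Hence $\Lambda$ acts on $f_{M!}\mathbb E$, and we can form the localization $(f_{M!}\mathbb E)_\kappa$. On the cohomology of a fiber, $\Lambda$ acts through $\pi_0(\mathcal P_{M,a})$.

(b) The map $\Lambda\to\pi_0(\mathcal P_{G,a})$ is surjective, and $\kappa$ factors through it if and only if $a\in\mathcal A_H$. This is [N, §4.10 and §6.3]. No twisted forms of $H$ occur, because $X$ is simply connected. In characteristic $\ell$, one applies the result to the Teichmüller lift of $\kappa$.

For $a\in\mathcal A_H$, the resulting character of $\mathcal P_{G,a}$ is $\kappa$ applied to the change in degree of an $H$-bundle. It therefore restricts, at each point of $X$, to the local character of 0.2(b).

### 1.2. Tangent vectors

**1.2.1. Construction.** Let $a\in\mathcal A_M(\Omega)$, and let $\mathfrak s$ be the Lie algebra of the generic fiber of $J_{M,a}$. Write $\chi:\mathfrak t\to\mathfrak c_M$ for the quotient map.

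At a point $x\in X(\Omega)$ with local coordinate $u$, choose a lift $\gamma_x\in\mathfrak t(\Omega[[u^{1/e}]])$ of $a$, where $e=|W|$. This embeds the completion $\mathfrak s_x$ in $\mathfrak t(\Omega((u^{1/e})))$, and so gives it a valuation. The conditions $\operatorname{val}\ge0$ and $\operatorname{val}>-1$ at all points define vector bundles $\mathfrak s_{\ge0}\subseteq\mathfrak s_{>-1}$ on $X$. They are dual to each other under a nondegenerate $W$-invariant form.

A global section of $\mathfrak s_{\geq0}$ is locally constant on the normalized cameral cover. Thus $H^0(X,\mathfrak s_{\ge0}(-1))=0$, and by duality
$$\mathfrak s_{>-1}\simeq\textstyle\bigoplus_i\mathcal O_X(n_i)\quad\text{with all }n_i\ge0.\tag{1.1}$$

Define
$$V_a=d\chi\big(H^0(X,\mathfrak s_{>-1}(d))\big).$$
By the next lemma, this is a subspace of $T_a\mathcal A_M$. By the chain rule, it is unchanged under the embeddings $\mathcal A_{M'}\subseteq\mathcal A_M$.

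**Lemma 1.2.2.** *(a) At every point of $\overline{\mathcal M}_M$ above $a$, the image of the differential of $\overline{\mathcal M}_M\to\mathcal A_M$ contains $V_a$.*

*(b) The stack $\overline{\mathcal M}_M$ is smooth, and so is the map $v:\mathcal M_M\to\mathfrak t$.*

*Proof.* The deformation complex of $(E,\phi)$ is
$$\mathcal C=[\operatorname{ad}E\xrightarrow{\operatorname{ad}\phi}\operatorname{ad}E(d)],$$
in degrees $0$ and $1$. Local sections of its kernel $\mathcal J$ have integral eigenvalues, so $\mathcal J\subseteq\mathfrak s_{\ge0}$. An invariant form identifies the cokernel modulo torsion with $\mathcal J^\vee(d)\supseteq\mathfrak s_{>-1}(d)$.

Since $X$ is a curve, the map $\mathbb H^1(\mathcal C)\to H^0(\mathcal J^\vee(d))$ is surjective. Its composite with $d\chi$ is the differential of the Hitchin map. This proves (a).

By (1.1), we have $\mathbb H^2(\mathcal C(-j))=H^1(\mathcal J^\vee(d-j))=0$ for $j=0,1$. Hence $\overline{\mathcal M}_M$ is smooth, and evaluation at $0$ is a smooth map to $[\mathfrak m/M]$. The Grothendieck–Springer resolution is smooth over $\mathfrak t$, which gives (b). ∎

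For $a\in\mathcal A_G(\Omega)$, put $R_x=\{\alpha\in R\mid\operatorname{val}\alpha(\gamma_x)>0\}$. Call $a$ *nodal* if, for every $x$, either $R_x=\emptyset$, or $R_x=\{\pm\alpha\}$ and $\operatorname{val}\alpha(\gamma_x)\le1$.

**Lemma 1.2.3.** *Let $Z\subseteq\mathcal A_G$ be an irreducible closed subvariety with geometric generic point $a$. If $V_a\subseteq T_aZ$, then $a$ is nodal.*

*Proof.* Let $k_0=k(Z)$ and $\Omega=\overline{k_0}$, so that $T_aZ=\operatorname{Der}_k(k_0,\Omega)$. Since $R_\infty=\emptyset$, we may fix $x\in\mathbb A^1(\Omega)$. Let $Q$ be its minimal polynomial over $k_0$, and put $u=t-x$.

**Step 1.** The derivations $\partial$ with $Q^\partial(x)=0$ form a subspace of codimension at most one. Each of them extends to $k_0(x)$ with $\partial x=0$, whether or not $Q$ is separable. It then extends to the separable closure $k_1$ of $k_0(x)$.

Since $p\nmid|W|$, the series $\gamma_x$ has coefficients in $k_1$. Applying $\partial$ to the coefficients of $a=\chi(\gamma_x)$ gives
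$$\partial a=d\chi(\partial\gamma_x),\qquad\operatorname{val}\alpha(\partial\gamma_x)\ge\operatorname{val}\alpha(\gamma_x).$$
The map $d\chi$ is invertible at $\gamma_x$ over the fraction field. The hypothesis therefore implies that the inequalities
$$\operatorname{val}\alpha(z)\ge\operatorname{val}\alpha(\gamma_x)\qquad(\alpha\in R)\tag{1.2}$$
hold for all $z$ in a subspace of codimension at most one of $H^0(X,\mathfrak s_{>-1}(d))$.

**Step 2.** The local monodromy preserves $R_x$. So we can write $\mathfrak s_x=\mathfrak s'\oplus\mathfrak s''$, where $\mathfrak s'$ corresponds to the span of the coroots of $R_x$, and $\mathfrak s''$ is killed by $R_x$. By (1.1), the space $H^0(X,\mathfrak s_{>-1}(d))$ surjects onto
$$\mathfrak s'_{>-1}/u^2\mathfrak s'_{>-1}=\mathfrak s'_{>-1}/\mathfrak s'_{>1}.$$

Condition (1.2) forces the $\mathfrak s'$-component of $z$ into $\mathfrak s'_{>0}=u\mathfrak s'_{>-1}$, which has codimension $\operatorname{rk}R_x$. Hence $\operatorname{rk}R_x\le1$. If $R_x=\{\pm\alpha\}$ and $\operatorname{val}\alpha(\gamma_x)>1$, then (1.2) forces that component into $\mathfrak s'_{>1}$. This has codimension two, a contradiction. ∎

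## 2. Vanishing cycles

### 2.1. A continuation principle

**2.1.1. Test functions.**

(a) Let $y=(a,v)$ be a geometric point of $\mathcal A'_M$, and let $g$ be a function defined near $y$ with $g(y)=0$. We call $g$ a *test function at $y$* in either of the following cases:

- $g$ is the pullback of a nonzero linear form on $\mathfrak t$;
- $v$ is regular, so that $T_y\mathcal A'_M=T_a\mathcal A_M$, and $dg$ does not vanish on $V_a$.

By Lemma 1.2.2, $g\circ f_M$ is then smooth at every point above $y$.

(b) We call $\mathcal K\in D(\mathcal A'_M)$ *$V$-acyclic* if $\Phi_g(\mathcal K)_y=0$ for all $y$ and all test functions $g$ at $y$. This property is preserved by cones and colimits, and hence by localization. It is also preserved by $\nu_{w*}$, because test functions pull back to test functions.

**Proposition 2.1.2.** *Let $\mathcal K\in D(\mathcal A'_G)$ be $V$-acyclic and cohomologically bounded. Suppose that $\mathcal K_{(a,v)}=0$ whenever $a$ is nodal and $v$ is regular. Then $\mathcal K=0$.*

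*Proof.* Suppose not. Choose a point $y=(a,v)$ with $\mathcal K_y\ne0$ such that the stalks at all proper generizations of $y$ vanish. Let $Z'$ be the closure of $y$.

Each cohomology sheaf of $\mathcal K$ is a union of constructible subsheaves, and each of these is supported on $Z'$ near $y$. So for every function $g$ vanishing on $Z'$, we have $\Psi_g(\mathcal K)_y=0$, and hence $\Phi_g(\mathcal K)_y\neq0$. Thus no test function at $y$ vanishes on $Z'$.

Taking $g$ to be a root shows that $v$ is regular. The second kind of test function then shows that $V_a\subseteq T_yZ'$. By Lemma 1.2.3, applied to the image of $Z'$ in $\mathcal A_G$, the point $a$ is nodal. This contradicts the hypothesis. ∎

### 2.2. Application to Hitchin spaces

If $f_M$ were proper, $f_{M!}\mathbb E$ would be $V$-acyclic by 2.1.1(a). We reduce to the proper case by a Harder–Narasimhan stratification.

**2.2.1. Stability.** We recall results of Chaudouard and Laumon [CL1, §§4–6].

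(a) Let $m\in\overline{\mathcal M}_M(\Omega)$ lie above $a$. Let $P=LN\subseteq M$ be a parabolic subgroup with $L\supseteq T$ and $a\in\mathcal A_L$. Then $m$ has a unique reduction $m_P$ whose Levi quotient $m_L\in\overline{\mathcal M}_L$ lies above $a$.

Define the polyhedron $\Delta_m\subseteq\Lambda_{\mathbb R}$ by the inequalities
$$\langle\varpi,x+\deg m_L\rangle\le0,$$
where $P$ runs over these parabolic subgroups and $\varpi$ over the fundamental weights of $P$.

(b) As $P$ runs over the minimal such subgroups, the points $-\deg m_L$ form a positive orthogonal family. Consequently, for any $P$ as in (a), the equations $\langle\varpi,x+\deg m_L\rangle=0$ cut out the same nonempty subset in $\Delta_m$ and in $\Delta_{m_L}$.

(c) Fix $\xi\in\Lambda_{\mathbb R}$ on which no nonzero character of $T$ takes a rational value. Call $m$ *semistable* if $\xi\in\Delta_m$. If $M$ is semisimple, the semistable locus is an open Deligne–Mumford substack, proper over $\mathcal A_M$.

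**Proposition 2.2.2.** *The complex $f_{M!}\mathbb E$ is $V$-acyclic.*

*Proof.* We work over one connected component of $\operatorname{Bun}_M$ at a time.

**Step 1.** Fix a $W$-invariant Euclidean structure on $\Lambda_{\mathbb R}$, and let $\xi-\mu(m)$ be the point of $\Delta_m$ nearest to $\xi$.

Let $\mu$ lie in the span of the coroots of $M$, and let $P=LN$ be the parabolic subgroup that it defines. By 2.2.1(b), we have $\mu(m)=\mu$ exactly when $a\in\mathcal A_L$, the Higgs bundle $m_L$ is semistable, and
$$\langle\varpi,\xi-\mu+\deg m_L\rangle=0\quad\text{for all fundamental weights }\varpi\text{ of }P.$$
Let $\overline{\mathcal M}_\mu$ be the stack of $P$-Higgs bundles satisfying these conditions. Only finitely many $\mu$ of bounded norm occur, and each involves finitely many components of $\operatorname{Bun}_L$.

**Step 2.** The map from $\overline{\mathcal M}_\mu$ to the semistable locus in these components is an iterated torsor under vector bundles. To see this, filter $N$ with vector group quotients $\mathfrak n_i$. Lifting across one step is governed by the complex
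$$\mathfrak n_{i,E}\xrightarrow{\operatorname{ad}\phi}\mathfrak n_{i,E}(d).$$
Its differential is generically invertible, because $\tau$ is regular. So its hypercohomology is concentrated in degree one and has constant rank.

In particular, $\overline{\mathcal M}_\mu$ is of finite type, by 2.2.1(c) for $L/Z(L)$.

**Step 3.** Under specialization of $m$, the reduction $m_P$ degenerates to a generalized reduction in the sense of Drinfeld. Its saturation is the $P$-reduction of the special member. Hence the numbers $\langle\varpi,\deg m_L\rangle$ can only increase, and if none increases then $m_P$ extends.

Thus $\Delta_m$ can only shrink, and $|\mu(m)|$ can only increase. If $|\mu(m)|$ is unchanged, then so is $\mu(m)$, by uniqueness of the nearest point.

Together with Step 2, this shows that the loci $|\mu(m)|\le n$ are open and of finite type. They are stratified by the loci $\mu(m)=\mu$. The map from $\overline{\mathcal M}_\mu$ to the corresponding stratum is proper and bijective on geometric points, so it is a universal homeomorphism.

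**Step 4.** Pull this stratification back to $\mathcal M_M$. Refine it by the relative position of the Borel reduction at $0$ and the $P$-reduction.

Each new stratum maps to the semistable part $\mathcal M_L^{\rm ss}$ of $\mathcal M_L$. On it, $f_M$ factors through $\nu_w\circ f_L$ for some $w\in W_M$. The map to $\mathcal M_L^{\rm ss}$ is again an iterated torsor under vector bundles over a union of components. The proof is that of Step 2, with $\mathfrak n_{i,E}$ replaced by its subsheaf of sections compatible with the Borel reduction at $0$.

Therefore $f_{M!}\mathbb E$ is a colimit of finite extensions of shifts and twists of the complexes $\nu_{w*}(f_L|_{\mathcal Y})_!\mathbb E$. Here $\mathcal Y$ is the part of $\mathcal M_L^{\rm ss}$ above one component of $\operatorname{Bun}_L$.

**Step 5.** Let $\overline{\mathcal Y}\to\mathcal A'_L$ be the base change of the stack of semistable $L/Z(L)$-Higgs bundles with a Borel reduction at $0$. It is a proper Deligne–Mumford stack over $\mathcal A'_L$, by 2.2.1(c).

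On $\mathbb P^1$, a component of $\operatorname{Bun}_L$ is a $Z(L)$-gerbe over a component of $\operatorname{Bun}_{L/Z(L)}$. Hence $\mathcal Y$ is a $T/Z(L)$-torsor over an open and closed part of $\overline{\mathcal Y}$. The $!$-direct image of $\mathbb E$ along this torsor has constant cohomology sheaves.

A test function at $y$ becomes smooth along the fiber over $y$. So the vanishing cycles of this direct image are zero along that fiber. Finally, $!$-direct image along a proper Deligne–Mumford morphism commutes with vanishing cycles. In characteristic $\ell$, one checks this by factoring through the coarse space, over which the functor is locally a finite direct image followed by homology of a finite group. ∎

## 3. The endoscopic correspondence

### 3.1. Construction

There is a canonical homomorphism $J_G\to J_H$ over $\mathfrak c_H$ [N, §2.5]. By the Galois description of regular centralizers, it is an isomorphism over $\mathfrak c_H^\circ=\{\operatorname{Res}\neq0\}$. The Kostant sections identify the regular loci of $[\mathfrak g/G]$ and $[\mathfrak h/H]$ with $BJ_G$ and $BJ_H$. We obtain a morphism
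$$[\mathfrak g^{\rm reg}/G]\times_{\mathfrak c_G}\mathfrak c_H\longrightarrow[\mathfrak h^{\rm reg}/H].\tag{3.1}$$
It is compatible with dilations by squares, so it applies to Higgs fields with values in $\mathcal O_X(d)$.

**Lemma 3.1.1.** *Over $\mathfrak c_H^\circ$, the morphism (3.1) extends uniquely to an isomorphism*
$$[\mathfrak g/G]\times_{\mathfrak c_G}\mathfrak c_H^\circ\simeq[\mathfrak h/H]\times_{\mathfrak c_H}\mathfrak c^\circ_H.$$

*Proof.* Both stacks are smooth with affine diagonal, and their nonregular loci have codimension at least two. An extension is therefore unique up to unique isomorphism, and it suffices to construct it étale locally.

Let $v\in\mathfrak t$ lie above $\mathfrak c_H^\circ$. Its centralizers in $G$ and $H$ have the same root datum; call this group $L$. The map $\mathfrak c_L\to\mathfrak c_H$ is étale near the image of $v$, and there both stacks pull back to $[\mathfrak l/L]$. On the regular locus, this identification differs from (3.1) by a $J_L$-torsor on the base. That torsor is locally trivial. ∎

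By uniqueness, the extension is compatible with dilations by squares, with twisting by $J$-torsors, and with Frobenius.

**3.1.2. The cycles.** Put $n=d\,|R\smallsetminus R_H|/2$. For $a\in\mathcal A_H$, the polynomial $\operatorname{Res}(a)$ has degree exactly $n$.

(a) Let $\mathrm{Hk}$ classify pairs $(m_G,m_H)\in\mathcal M_G\times_{\mathcal A_G}\mathcal M_H$ together with an isomorphism between them, in the sense of Lemma 3.1.1, away from the relative divisor $t\operatorname{Res}(a)=0$. The isomorphism is required to respect the rigidifications. Each projection of $\mathrm{Hk}$ is closed in a twisted Beilinson–Drinfeld flag variety, and so is ind-proper.

(b) For $w\in W$, let $U_w\subseteq\mathcal M_G\times_{\mathcal A'_G,\nu_w}\mathcal A'_H$ be the open subspace where $v$ is regular and $\phi$ is regular at the zeros of $\operatorname{Res}(a)$. The morphism (3.1) and Lemma 3.1.1 define a map
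$$\pi_w:U_w\to\mathcal M_H.$$
It is a torsor over an open subspace of $\mathcal M_H$, under the kernel of $\mathcal P_G|_{\mathcal A_H}\to\mathcal P_H$. This kernel is smooth, of finite type and of dimension $n$ [N, §4.17].

(c) Let $C_w\subseteq\mathrm{Hk}$ be the closure of the graph of $\pi_w$. The space $U_w$ is quasi-compact over both $\mathcal M_G$ and $\mathcal M_H$, so $C_w$ is proper over both. It has pure dimension $\dim\mathcal M_H+n$. Since $\mathcal M_H$ is smooth, $[C_w]$ is a correspondence of degree $n$.

The subspace $C_w$ is $\mathcal P_G$-invariant. Hence $[C_w]$ is the pullback of the fundamental class of the quotient stack $[C_w/\mathcal P_G]$.

(d) Choosing representatives for $W/W_H$, we obtain a $\Lambda$-equivariant morphism
$$\mathbf c:f_{G!}\mathbb E\longrightarrow\bigoplus_{w\in W/W_H}\nu_{w*}f_{H!}\mathbb E[-2n](-n).\tag{3.2}$$

### 3.2. The global isomorphism

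**3.2.1. The product formula.** Fix $a\in\mathcal A_H(\Omega)$, and let $\Sigma$ be the set of zeros of $t\operatorname{Res}(a)$. For $M=G,H$, put
$$Y_M=\mathrm{Fl}_{M,0}\times\prod_{x\in\Sigma\smallsetminus0}\mathrm{Gr}_{M,x}.$$
The factors are the affine Springer fibers of the Kostant representative of $a$ at the indicated points, taken in the affine flag variety at $0$ and in the affine Grassmannian elsewhere.

Let $S_x$ be the centralizer torus at $x$, and put $\Pi=\prod_{x\in\Sigma}LS_x/L^+J_{G,a}$. This group acts on $Y_G$ and $Y_H$, and it maps to $\mathcal P_{G,a}$. Let $\mathcal N$ be the space of rigidified $G$-Higgs bundles above $a$ that are regular on $\Sigma$, with no Borel reduction.

Gluing gives universal homeomorphisms
$$[(Y_M\times\mathcal N)/\Pi]\longrightarrow\mathcal M_{M,a}.\tag{3.3}$$
This is the product formula [N, §4.15], extended beyond the anisotropic locus in [Y2] and [BČ], with the factors outside $\Sigma$ absorbed into $\mathcal N$. For $M=H$ we also use Lemma 3.1.1, and the fact that the surjections from the local and global Picard groups of $G$ to those of $H$ have the same kernel.

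Likewise $\mathrm{Hk}_a=[(Y_G\times Y_H\times\mathcal N)/\Pi]$. Thus the fibers of our correspondences lie over the stack $\mathcal B=[\mathcal N/\Pi]$.

**3.2.2. A node.** Suppose that $R_x=\{\pm\alpha_x\}$, with $\alpha_x\notin R_H$ and $\operatorname{val}\alpha_x(\gamma_x)=1$. Then $\mathrm{Gr}_{H,x}=\Lambda$. The fiber $\mathrm{Gr}_{G,x}$ is a union of infinite chains of projective lines, which join $\lambda$ to $\lambda+\alpha_x^\vee$ for $\lambda\in\Lambda$. The local Picard group is $\mathbb G_m\times\Lambda$. It acts simply transitively on the regular locus, which is the complement of the double points [N, §8.3].

It follows that the groups $H_2(\mathrm{Gr}_{G,x})$ and $H^2_c(\mathrm{Gr}_{G,x})$ are free of rank one over $\mathbb E[\Lambda]$. All other homology and compactly supported cohomology groups are killed by $1-\alpha_x^\vee$.

**Theorem 3.2.3.** *The morphism (3.2) becomes an isomorphism after localization at $\kappa$.*

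*Proof.* The localized cone is bounded, and it is $V$-acyclic by Proposition 2.2.2. By Proposition 2.1.2, it suffices to consider a point $y=(a,v)$ with $a$ nodal and $v$ regular.

If $a\notin\mathcal A_H$, both localized stalks vanish, by 1.1.3(b). So assume that $a\in\mathcal A_H$. Exactly one coset $w$ contributes to the right side of (3.2).

Let $x$ be a zero of $\operatorname{Res}(a)$. Then $R_x=\{\pm\alpha_x\}$ with $\alpha_x\notin R_H$. The $H$-cameral cover is therefore unramified at $x$, so $\operatorname{val}\alpha_x(\gamma_x)$ is an integer and equals $1$. Hence there are $n$ such points, all as in 3.2.2.

Let $q_G$ and $q_H$ be the maps to $\mathcal B$ from the two Hitchin fibers over $y$. The fibers of $q_G$ have dimension $n$, and those of $q_H$ are discrete. The stalk $\mathbf c_y$ is obtained by applying $R\Gamma_c(\mathcal B,-)$ to a morphism
$$q_{G!}\mathbb E\to q_{H!}\mathbb E[-2n](-n).\tag{3.4}$$

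The complement of $U_w$ has dimension less than $n$ in each fiber of $q_G$. So in degree $2n$, the map (3.4) is the trace map of $\pi_w$. Over $y$, the map $\pi_w$ is surjective with fibers $\mathbb G_m^n$. Hence (3.4) is an isomorphism in degree $2n$.

By 3.2.2 and the Künneth formula, the other cohomology sheaves of $q_{G!}\mathbb E$ are killed by
$$\delta=\prod_{x\in\Sigma\smallsetminus0}(1-\alpha_x^\vee)\in\mathbb E[\pi_0(\Pi)].$$
A power of $\delta$ therefore kills the cohomology of the cone of $\mathbf c_y$. On that cohomology, $\Pi$ acts through $\pi_0(\mathcal P_{G,a})$. By 1.1.3(b),
$$\kappa(\delta)=\prod_x\big(1-\kappa(\alpha_x^\vee)\big)\neq0.$$
So the localized cone vanishes at $y$. ∎

### 3.3. Compatibility of actions

**3.3.1. Lusztig's operators as correspondences.** Let $M=G$ or $H$.

The operator of a simple affine reflection is pulled back from the Springer action for the Levi quotient of a parahoric subgroup. It is thus given by a correspondence of degree zero on the associated Steinberg stack. Pull this correspondence back to $\mathcal M_M$ by restricting Higgs bundles to the formal disc at $0$. Elements of length zero act on $\mathcal M_M$ by automorphisms.

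Writing $w\in\widetilde W_M$ as a word in these generators, we obtain a correspondence $u^M_w$ on $\mathcal M_M$, supported on modifications at $0$. It has two properties.

- Under (3.3), it induces Lusztig's operator $w$ on $H_*(Y_M)$. This follows from base change.
- Over $\mathfrak t^{\rm rs}$, it is the graph of the geometric action of $w$. There the Higgs bundle reduces to $T$ on the disc at $0$. The group $W_M$ changes the Borel reduction, and $\Lambda$ modifies the $T$-bundle.

**Proposition 3.3.2.** *After restriction to any fiber of $v:\mathcal M_H\to\mathfrak t$, we have the following equalities of correspondences supported on $\mathrm{Hk}$:*
$$u^G_w\circ[C_1]=[C_w]\quad(w\in W),\qquad u_w^G\circ[C_1]=[C_1]\circ u^H_w\quad(w\in\widetilde W_H).$$

*Proof.* Both equalities hold over $\mathfrak t^{\rm rs}$, by 3.3.1 and the construction of $\pi_w$. Let $u$ be the difference of the two sides. We view it as a class on a closed subspace of $\mathrm{Hk}$ that is proper over both factors.

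Given $v\in\mathfrak t(\Omega)$, restrict to a line through $v$ that meets $\mathfrak t^{\rm rs}$, and remove its other nonregular points. Let $i$ be the inclusion of the fiber over $v$ into the restriction of $\mathcal M_H$. The class $u$ vanishes away from this fiber, so it comes from a class with coefficients in $p_2^!i_*i^!\mathbb E$.

Its restriction to the fiber is obtained by applying the map $i^!\mathbb E\to i^*\mathbb E$. By Lemma 1.2.2(b), this map is pulled back from the line, where it is zero for degree reasons. ∎

## 4. Completion of proofs

### 4.1. Proof of Theorem A

**Step 1. Globalization.** There is an integer $n_0>r$ such that changing $b$ modulo $t^{n_0}$ does not change the two affine Springer fibers, nor the actions on their homology; see [N, §3.5] and [Y2, §2]. The identification is conjugation by an element of a deep congruence subgroup that matches the centralizers. This element is unique up to a connected subgroup of $LS$, so the identification is canonical on homology.

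Take $d\ge n_0+2$. Let $\mathcal A(b)\subseteq\mathcal A_H$ be the locus where $a\equiv b \pmod {t^{n_0}}$. It is an affine space bundle over $\mathfrak t^{\rm rs}$. Let $a\in\mathcal A(b)(\Omega)$ be its geometric generic point.

For each $x\ne0,\infty$, evaluation from $\mathcal A(b)$ to the first jets at $x$ is smooth. The jets that fail to be transversal to the reduced divisor $\operatorname{Res}\cdot\operatorname{disc}_H=0$ have codimension two. Hence $a$ is transversal to this divisor away from $0$.

Therefore $\Sigma\smallsetminus0$ consists of $n-r$ points as in 3.2.2. Outside $\Sigma$ the discriminant has only simple zeros, so every Higgs field above $a$ is regular there. Thus $\mathcal N$ is a torsor under $\mathcal P=\mathcal P_{G,a}$.

**Step 2. The local correspondence.** By (3.3), we have $[\mathcal M_{M,a}/\mathcal P]=[Y_M/\Pi]$. By 3.1.2(c), the classes $[C_w]$ therefore restrict to $\Pi$-equivariant correspondences between $Y_G$ and $Y_H$.

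Let $\mathcal K\in D(B\Pi)$ be the cone of the resulting map
$$R\Gamma_c(Y_G)\to\bigoplus_{w\in W/W_H}R\Gamma_c(Y_H)[-2n](-n).\tag{4.1}$$
The sum of the stalks of the cone of (3.2) over the points $(a,v)$ is $R\Gamma_c(\mathcal B,\mathcal K)$. Here $\mathcal K$ is pulled back along $\mathcal B\to B\Pi$.

**Step 3. Finiteness and duality.** The cocharacters of the maximal split subtori of the $S_x$ give a lattice $\Lambda_0\subseteq\Pi$. It acts freely on each $Y_M$, with proper quotient [KL].

Stratify $Y_M/\Lambda_0$ so that the covering is trivial over each stratum. This exhibits the constant sheaf on $Y_M$ as a finite extension of sheaves induced from sheaves with proper support. Verdier duality commutes with this induction.

It follows that $R\Gamma_c(Y_M)$ is a perfect complex of $\mathbb E[\Lambda_0]$-modules, with dual $R\Gamma_c(Y_M,\omega)$ under the pairing
$$(x,y)\mapsto\sum_{\lambda\in\Lambda_0}\langle x,\lambda y\rangle\lambda.$$
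This duality takes the map induced by a correspondence to its transpose, and the action of $g\in\Pi$ to that of $g^{-1}$. In particular, the groups $H^j(\mathcal K)$ are finitely generated over $\mathbb E[\pi_0(\Pi)]$.

**Step 4. Nakayama's lemma.** Let $Q$ be a finitely generated $\mathbb E[\pi_0(\Pi)]$-module, viewed as a sheaf on $\mathcal B$. The group $\pi_0(\mathcal P)$ acts on $H_c^*(\mathcal B,Q)$ by translation. The induced action of $\pi_0(\Pi)$ agrees with its action on the coefficients. Hence $Q_\kappa=0$ implies $H_c^*(\mathcal B,Q)_\kappa=0$.

The groups $H^i_c(\mathcal B,Q)$ vanish for $i>2\dim\mathcal B$. In top degree we have, up to a Tate twist,
$$H_c^{2\dim\mathcal B}(\mathcal B,Q)=Q\otimes_{\mathbb E[\pi_0(\Pi)]}\mathbb E[\pi_0(\mathcal P)].$$
If $Q_\kappa\ne0$, this module has nonzero fiber at $\kappa$, by Nakayama's lemma.

Suppose that $H^j(\mathcal K)_\kappa\ne0$ for some $j$, and take $j$ maximal. In the localized spectral sequence for $R\Gamma_c(\mathcal B,\mathcal K)$, the corner term
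$$H_c^{2\dim\mathcal B}\big(\mathcal B,H^j(\mathcal K)\big)_\kappa$$
is nonzero and survives. This contradicts Theorem 3.2.3. Thus $H^*(\mathcal K)_\kappa=0$.

**Step 5. Passage to homology.** The character $\kappa^{-1}$ defines the same group $H$ and the same correspondences. So Step 4 also gives $H^*(\mathcal K)_{\kappa^{-1}}=0$.

Let $c_w:H_{i-2n}(Y_H)(n)\to H_i(Y_G)$ be the transposed maps. By Step 3, the map
$$\sum_wc_w:\bigoplus_{w\in W/W_H}H_{i-2n}(Y_H)(n)\to H_i(Y_G)\tag{4.2}$$
is an isomorphism after localization at $\kappa$.

By Proposition 3.3.2, the map $c_1$ is $\widetilde W_H$-equivariant and $c_w=w\circ c_1$. Hence (4.2) is the map from the induced representation determined by $c_1$.

**Step 6. Removing the nodes.** Let $\Lambda'\simeq\Lambda^{n-r}$ be the factor of $\pi_0(\Pi)$ coming from $\Sigma\smallsetminus0$. Apply $-\otimes_{\mathbb E[\Lambda']}\kappa$ to $c_1$.

By 3.2.2, this turns each Künneth factor $H_*(\mathrm{Gr}_{H,x})$ into $\mathbb E$ in degree $0$. It turns each factor $H_*(\mathrm{Gr}_{G,x})$ into $\mathbb E(1)$ in degree $2$. In both cases, the generator is the class of the irreducible component through the Kostant point. Since there are $n-r$ nodes, we obtain an equivariant map
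$$c:H_{i-2r}(\mathrm{Fl}_{H,\gamma_H})(r)\to H_i(\mathrm{Fl}_{G,\gamma}).$$
Tensor products commute with localization and preserve isomorphisms. Part (a) now follows from Step 5.

**Step 7. Frobenius.** In the situation of part (b), the variety $\mathcal A(b)$ is defined over $\mathbb F_q$. Extend Frobenius to an automorphism of $\Omega$ fixing $\mathbb F_q(\mathcal A(b))$. It fixes $a$, and it acts on all the spaces above. On both Hitchin bases we let it act on $\tau$ through $\sigma_H$.

On the parameter $v$, Frobenius acts through $\sigma_G$ for $G$ and through $\sigma_H$ for $H$. It therefore carries $C_1$ to $C_{w_H^{-1}}$. This gives
$$\sigma_G\circ c_1=c_{w_H^{-1}}\circ\sigma_H=w_H^{-1}\circ c_1\circ\sigma_H.$$

Frobenius preserves $\kappa|_{\Lambda'}$. It permutes the generators used in Step 6, which have even degree, so no sign arises. Hence $c\circ\sigma_H=w_H\sigma_G\circ c$. ∎

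### 4.2. Proofs of the corollaries

**4.2.1. Proof of Corollary B.** We use Yun's theorem [Y2], with the sign convention of [BV, Appendix B]. It says that $H_i(\mathrm{Fl}_{G,\gamma})$ has a finite equivariant filtration on whose graded pieces $\mathbb E[\Lambda]^W$ acts through the canonical map to $\mathbb E[\pi_0(LS)]$, composed with inversion.

Choose a lift of the image of $\gamma$ to $\mathfrak t(k[[t^{1/e}]])$, and let $w_\gamma\in W$ be its monodromy. Then $\pi_0(LS)=\Lambda/(1-w_\gamma)\Lambda$. By Yun's theorem, the left side of the corollary is the direct sum of its localizations at the $w_\gamma$-invariant characters in the orbit $W\kappa$.

Since $Z(G)$ is connected, the stabilizer of $\kappa$ in $W$ is $W_H$. So these characters correspond bijectively to the lifts $b$.

Apply Theorem A to each $b$. As a $\Lambda$-module, the induced representation is the sum of the translates of $H_{i-2r}(\mathrm{Fl}_{H,\gamma_H})_\kappa(r)$ by the cosets in $W/W_H$. By Yun's theorem for $H$, only the trivial coset contributes to $H_j(\Lambda,-\otimes\kappa)$, and in that term the localization may be omitted. This gives the required $W_H$-equivariant isomorphism.

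In the rational case, choose $c$ for one $b$ in each Frobenius orbit, using Theorem A(b) over the field of definition of $b$. Transporting these maps along the orbits makes the isomorphism commute with Frobenius. ∎

**4.2.2. Proof of Corollary C.** With coefficients of characteristic zero, we have $H_*(\mathrm{Gr}_{G,\gamma})=H_*(\mathrm{Fl}_{G,\gamma})^W$. Taking $W$-invariants in Theorem A therefore gives Frobenius-equivariant isomorphisms
$$H_{i-2r}(\mathrm{Gr}_{H,\gamma_H})_\kappa(r)\simeq H_i(\mathrm{Gr}_{G,\gamma})_\kappa,$$
and likewise for $\kappa^{-1}$.

By the trace formula of [GKM, §15] or [N, §8.2], a $\kappa$-orbital integral of the unit function is the alternating trace of Frobenius on the derived $\kappa$-twisted $\pi_0(LS)$-coinvariants of this homology, times a volume depending only on $S$. These coinvariants depend only on the localizations above.

For $H$, the element $\kappa$ is central in the dual group, so the $\kappa$-orbital integral is the stable orbital integral. The Tate twist contributes the factor $q^r$. ∎

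## References

[BČ] A. Bouthier, K. Česnavičius, *Torsors on loop groups and the Hitchin fibration*, Ann. Sci. Éc. Norm. Supér. 55 (2022).

[BKV] A. Bouthier, D. Kazhdan, Y. Varshavsky, *Perverse sheaves on infinite-dimensional stacks, and affine Springer theory*, Adv. Math. 408 (2022).

[BV] R. Bezrukavnikov, Y. Varshavsky, *Affine Springer fibers and depth zero L-packets*, arXiv preprint (2021).

[CL1] P.-H. Chaudouard, G. Laumon, *Le lemme fondamental pondéré. I. Constructions géométriques*, Compos. Math. 146 (2010).

[CL2] P.-H. Chaudouard, G. Laumon, *Le lemme fondamental pondéré. II. Énoncés cohomologiques*, Ann. of Math. 176 (2012).

[DH] S. Diaz, J. Harris, *Ideals associated to deformations of singular plane curves*, Trans. Amer. Math. Soc. 309 (1988).

[FGS] B. Fantechi, L. Göttsche, D. van Straten, *Euler number of the compactified Jacobian and multiplicity of rational curves*, J. Algebraic Geom. 8 (1999).

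[GKM] M. Goresky, R. Kottwitz, R. MacPherson, *Homology of affine Springer fibers in the unramified case*, Duke Math. J. 121 (2004).

[HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.

[KL] D. Kazhdan, G. Lusztig, *Fixed point varieties on affine flag manifolds*, Israel J. Math. 62 (1988).

[La] G. Laumon, *Fibres de Springer et jacobiennes compactifiées*, in Algebraic Geometry and Number Theory, Progr. Math. 253 (2006).

[Lu] G. Lusztig, *Affine Weyl groups and conjugacy classes in Weyl groups*, Transform. Groups 1 (1996).

[MS] L. Migliorini, V. Shende, *Higher discriminants and the topology of algebraic maps*, Algebr. Geom. 5 (2018).

[MSV] L. Migliorini, V. Shende, F. Viviani, *A support theorem for Hilbert schemes of planar curves, II*, Compos. Math. 157 (2021).

[N] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS 111 (2010).

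[Y1] Z. Yun, *Towards a global Springer theory III: Endoscopy and Langlands duality*, arXiv preprint (2009).

[Y2] Z. Yun, *The spherical part of the local and global Springer actions*, arXiv:1106.2259.
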